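\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{alg}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cc}{\mathbf c}
\newcommand{\nn}{\mathbf n}
\newcommand{\MI}{\mathcal I}
\newcommand{\Law}{\mathcal L}
\newcommand{\Was}{\mathcal W_2}

\begin{document}

\title[HMC for convex gradient models]{Hamiltonian Monte Carlo Samples Every Convex Gradient Model in Almost Linear Time after Preprocessing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
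We study Hamiltonian Monte Carlo (HMC) for densities proportional to $\exp(-\sum f_{uv}(x_u-x_v))$, where the sum runs over the $m$ edges of an arbitrary graph and the $f_{uv}$ are arbitrary convex functions. We show that, after polynomial-time preprocessing, HMC with reflections returns independent samples of total variation error $\epsilon$ in expected time $m^{1+o(1)}\log^5(1/\epsilon)$ each. This bound involves no smoothness, strong convexity or condition number, and hard constraints are allowed. The main step is to show that every such model has a sparse preconditioner.
\end{abstract}

\maketitle

\section{Introduction}

Mangoubi and Smith \cite{MS} proved that ideal HMC mixes at a dimension-free rate on strongly log-concave targets. They also showed that, for smooth separable targets in $\R^n$, the leapfrog implementation needs about $n^{1/4}$ gradient evaluations. Both bounds deteriorate with the condition number $\kappa$, and they discuss how preconditioning might remove this dependence.

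The dependence on dimension has since been reduced to $n^{o(1)}$ for all well-conditioned targets \cite{OAI}. The dependence on $\kappa$ is unavoidable for black-box algorithms \cite{CDLLN}. It is also the main obstacle in many spatial models, where it is known as critical slowing down. For a target with hard constraints or kinks, $\kappa$ is infinite in every system of linear coordinates.

In this paper we remove the condition number, together with every fixed power of the dimension, for the \emph{convex gradient models}
\begin{equation}\label{eq:model}
\pi(x)\propto e^{-U(x)},\qquad U(x)=\sum_{e=(u,v)}f_e(x_u-x_v),\qquad x\in\R^n .
\end{equation}
The sum runs over the $m$ edges of a graph on $\{0,1,\dots,n\}$. We fix $x_0=0$, so edges to the vertex $0$ carry arbitrary convex single-site potentials. Examples include random surfaces and random Lipschitz functions, total variation denoising posteriors, isotonic regression and Bradley--Terry posteriors, and uniform distributions on order polytopes.

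One evaluation of $U$ costs $m$ operations. We show that, once a suitable mass matrix and starting point have been computed, one independent sample costs $m^{1+o(1)}$ operations. For sparse graphs this is the time needed to write down the sample, up to the factor $m^{o(1)}$. The preprocessing is done once. It takes polynomial time, and we do not claim that it is almost linear.

Our main technique concerns the mass matrix. It cannot be read off from $\nabla^2U$, which may vanish almost everywhere. However, after Gaussian noise is added to any list of coordinates, the Hessian of the resulting potential is a graph Laplacian. A few such Laplacians explain the covariance of a list of differences $x_u-x_v$ in terms of a much shorter list. Recursing gives a sparse matrix $B$ such that $BB^\top$ dominates the covariance and yet inflates a typical edge variance by only $m^{o(1)}$.

\subsection{Preliminary Notation}

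The letter $C$ denotes universal constants, which may change from line to line. By adding edges with $f_e=0$, we assume that $m$ exceeds a universal constant. We set $\ell=\log m$ and write $\Lambda$ for any quantity of the form
\[
\Lambda=\exp\big(C\sqrt{\log m\,\log\log m}\big)=m^{o(1)}.
\]
Throughout, $X\sim\pi$. For any pair $p=(u,v)$ of distinct vertices, $s_p=x_u-x_v$, and $\sigma_p$ is the standard deviation of $s_p$ under $\pi$. We write $\Law$ for the law of a random variable, $\MI$ for mutual information, $\Was$ for the Wasserstein distance and $\gamma$ for the standard Gaussian measure. The symbol $\preceq$ is the positive semidefinite order.

\subsection{Assumptions}

\begin{assumption}[Convexity]\label{as:convex}
Each $f_e:\R\to\R\cup\{+\infty\}$ is convex and lower semicontinuous, and $0<\int e^{-U}<\infty$.
\end{assumption}

In particular the graph is connected, so $n\le m$. Let $K_e\subset\R^2$ be the epigraph of $f_e$.

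\begin{assumption}[Computational Cost]\label{as:cost}
Real arithmetic, square roots, and Gaussian and exponential random variables have unit cost. For each edge, so do the following operations: evaluating $f_e$ or $f_e'$, and finding the first time that a given parabola in $\R^2$ leaves $K_e$, with a supporting line at the exit point. For the preprocessing, we are given concentric balls of radii $r_0<R_0$ that are contained in and contain $\{U\le\inf U+1\}$, respectively.
\end{assumption}

Finding an exit time is a root-finding problem in one variable. For hard constraints it is a quadratic equation. For piecewise quadratic $f_e$ it is an equation of degree at most four on each piece.

\subsection{Reflected HMC Dynamics}

We add one variable $t_e$ for each edge. Let $d=n+m$, $z=(x,t)\in\R^d$ and $z_e=(s_e,t_e)$. Define
\[
K=\{z: z_e\in K_e\text{ for all }e\},\qquad \cc\cdot z=\sum_e t_e,\qquad \mu(z)\propto e^{-\cc\cdot z}\mathbf 1_K(z).
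\]
Under $\mu$ we have $x\sim\pi$, and the variables $t_e-f_e(s_e)$ are standard exponentials, independent of each other and of $x$.

Fix a $d\times N$ matrix $B$ of rank $d$. Inside $K$, the position $z$ and the velocity $v\in\R^N$ follow
\begin{equation}\label{eq:flow}
\dot z=Bv,\qquad \dot v=-B^\top\cc .
\end{equation}
At a boundary point with outer normal $\nn$, the vector $v$ is reflected in the hyperplane orthogonal to $B^\top\nn$. These are Hamiltonian dynamics with inverse mass matrix $BB^\top$. The flow is defined almost everywhere and preserves $\mu\otimes\gamma$ (Appendix \ref{app:flow}).

\begin{alg}[Reflected HMC]\label{alg:hmc}
Given $Z_i$, draw $v\sim\gamma$ and $\tau\sim\mathrm{Exp}(1)$ independently. Run the flow from $(Z_i,v)$ for time $\tau$, and let $Z_{i+1}$ be the final position.
\end{alg}

Let $\Sigma_e$ be the covariance of $z_e$ under $\mu$. Let $B_e$ be the $2\times N$ matrix with $B_ev=(Bv)_e$. The total speed of the edges, each measured on its own scale, is
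\[
\Gamma(B)=m+\sum_e\|\Sigma_e^{-1/2}B_e\|_{\mathrm{op}} .
\]

\subsection{Main Results}

\begin{thm}[Almost Linear Time per Sample]\label{thm:main}
Let Assumptions \ref{as:convex} and \ref{as:cost} hold, and fix $0<\epsilon<1/3$. In time polynomial in $m$, $\log(R_0/r_0)$ and $\log(1/\epsilon)$, one can compute a matrix $B$ and a point $W$ such that the following holds with probability at least $9/10$. An implementation of Algorithm \ref{alg:hmc}, started from a small Gaussian perturbation of $W$, returns a point whose law is within $\epsilon$ of $\pi$ in total variation, in expected time at most
\[
m\,\exp\big(C\sqrt{\log m\,\log\log m}\big)\,\log^5(1/\epsilon).
\]
\end{thm}

The guarantee is conditional on $(B,W)$, which the sampler never modifies. Repeated runs therefore give independent samples.

\begin{cor}[Linear Extensions]
Consider a partial order with $n$ elements and $q$ cover relations. After polynomial-time preprocessing, which succeeds with probability $9/10$, independent $\epsilon$-uniform linear extensions can be generated in expected time $(n+q)^{1+o(1)}\log^5(1/\epsilon)$ each.
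\end{cor}

\begin{proof}
The uniform distribution on the order polytope has the form \eqref{eq:model} with $m=n+q$. A topological ordering gives balls with $R_0/r_0\le Cn^{3/2}$. Sorting the coordinates of a uniform point gives a uniform linear extension \cite{St}.
\end{proof}

Theorem \ref{thm:main} combines three results. The first holds for every closed convex $K\subset\R^d$, $d\ge2$, and every $\cc$ for which $\mu$ is a probability density.

\begin{thm}[Mixing of Ideal Dynamics]\label{thm:mix}
Suppose that $\Cov(\mu)\preceq BB^\top$. Let $Z_0\sim\mu$, and let $W$ be any random variable with $\MI(Z_0;W)<\infty$. Run Algorithm \ref{alg:hmc} with randomness independent of $(Z_0,W)$. Then, for $0<\eta<1/2$,
\[
\MI(Z_k;W)\le\Big(1-\frac1{C\log^2(d/\eta)}\Big)^k\MI(Z_0;W)+\eta .
\]
\end{thm}

\begin{thm}[Sparse Preconditioner]\label{thm:pre}
Under Assumption \ref{as:convex}, there is a matrix $B$ with at most $\Lambda$ nonzero entries in each row such that $\Cov(\mu)\preceq BB^\top$ and $\Gamma(B)\le m\Lambda$.
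\end{thm}

\begin{thm}[Simulation]\label{thm:sim}
Suppose that $B$ has at most $b$ nonzero entries in each row and that $\Gamma(B)\le\Gamma$. For $0<\eta<1/2$, one step of Algorithm \ref{alg:hmc} from $Z_i\sim\mu$ can be simulated exactly on an event $\mathcal E$ of probability at least $1-\eta$, with
\[
\E[\mathrm{cost}\cdot\mathbf 1_{\mathcal E}]\le Cb\,\Gamma\log^{3/2}(\Gamma/\eta).
\]
\end{thm}

\subsection{Literature Review}

For smooth targets, the bounds of \cite{MS} were sharpened in \cite{CV}. Subpolynomial dependence on dimension was obtained in \cite{OAI} and extended in \cite{Guo}. These results require a bounded Hessian.

For gradient models, the removal of critical slowing down is the goal of multigrid Monte Carlo \cite{GS}. When all the $f_e$ are quadratic, nearly linear time is known, with no separate preprocessing \cite{CCLPT}.

For hard constraints, Riemannian HMC mixes on a general polytope in $\widetilde O(m^{1/3}n^{4/3})$ steps \cite{GKV}; see \cite{CK,GSTY} for recent work on polytopes. Linear extensions can be sampled in time $O(n^3\log n)$ \cite{BD}. Wang \cite{Wa} recently gave a chain that mixes in $O(n\log n)$ steps, each of which may move an element across the whole list. To our knowledge, no almost linear bound per sample was known for the class \eqref{eq:model}, or for general order polytopes, even with polynomial preprocessing.

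We use several ideas from earlier work. HMC with reflections appears in \cite{PP,AD}. The use of the Brenier map to prove entropy decay for kinetic dynamics is due to Lu \cite{Lu}, and entropy decay for randomized HMC was proved in \cite{MW,MSWW}. Our Lemma \ref{lem:entropy} adapts that argument to reflections. Those papers assume a log-Sobolev or Talagrand inequality, whose constant need not be small here. We replace it using stochastic localization \cite{El}, in the spirit of \cite{EL,CE}. The recursion in Section \ref{sec:pre} is modelled on preconditioning chains for Laplacian systems \cite{ST}. The simulation in Section \ref{sec:sim} is a multilevel version of Verlet's neighbour lists \cite{Ve}.

\subsection{Paper Overview}

Section \ref{sec:tech} collects the main lemmas. Section \ref{sec:mix} proves Theorem \ref{thm:mix}, and Section \ref{sec:pre} proves Theorem \ref{thm:pre}. Section \ref{sec:sim} proves Theorems \ref{thm:sim} and \ref{thm:main}. Section \ref{sec:disc} lists open problems. The appendices contain the boundary estimates and the details of the preprocessing.

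\section{Technical Results}\label{sec:tech}

\subsection{Stochastic Localization}

Let $Z$ be isotropic and log-concave in $\R^d$, $d\ge2$, with density $e^{-\Phi}$. Let $\theta_t=tZ+\beta_t$, where $\beta$ is an independent Brownian motion, and let $\mathcal F_t$ be the filtration of $\theta$. The conditional law $\mu_t$ of $Z$ given $\mathcal F_t$ has density proportional to $e^{\theta_t\cdot z-t|z|^2/2-\Phi(z)}$. Denote its mean by $a_t$ and its covariance by $A_t$.

We use the following facts from \cite{KL}. The martingale $a_t$ converges to $a_\infty=Z$ and has quadratic variation $A_t^2\,dt$. We have $A_t\preceq I/t$ and $\frac d{dt}\E A_t=-\E A_t^2$. Finally, by \cite[Theorem 61]{KL},
\begin{equation}\label{eq:KL}
\P\big(\exists s\le t:\|A_s\|_{\mathrm{op}}\ge2\big)\le e^{-1/(Ct)}\qquad\text{for }t\le \frac1{C\log^2d}.
\end{equation}

The first lemma bounds a covariance by a few inverse Hessians. Hessians of convex functions are taken in the sense of Alexandrov.

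\begin{lemma}\label{lem:BL}
Let $Y$ be log-concave, of dimension between $2$ and $2m$, with density $e^{-\Phi}$ and covariance $\Sigma$. Put $\Xi(y)=(\nabla^2\Phi(y)+\Sigma^{-1})^{-1}$. Suppose that $\P(Y\notin\mathcal G)\le c_0/\ell^2$, where $c_0>0$ is a small universal constant. If $y_1,\dots,y_k$ are independent copies of $Y$ and $k=\lceil C\ell^3\rceil$, then with probability at least $1-m^{-10}$,
\[
\Sigma\preceq\sum_{l:\,y_l\in\mathcal G}\Xi(y_l).
\]
\end{lemma}

\begin{proof}
By affine invariance we may take $Y$ isotropic and localize it. Let $t=4c_0/\ell^2$. For $s\le t$, \eqref{eq:KL} gives $\E\|A_s\|_{\mathrm{op}}^2\le4+s^{-2}e^{-1/(Cs)}\le C$. Hence $\E A_t\succeq I/2$.

The Brascamp--Lieb inequality \cite{BL} gives $A_t\preceq\int(\nabla^2\Phi+tI)^{-1}d\mu_t$. (For nonsmooth $\Phi$, approximate by smooth convex functions whose Hessians converge almost everywhere, and use bounded convergence.) Since $(\nabla^2\Phi+tI)^{-1}\preceq\Xi/t$, taking expectations gives $\E\,\Xi(Y)\succeq tI/2$.

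As $0\preceq\Xi\preceq I$, it follows that $\E[\Xi(Y)\mathbf 1_{Y\in\mathcal G}]\succeq tI/4$. By the matrix Chernoff bound \cite{Tr}, the sum in the statement is at least $ktI/8\succeq I$, except with probability $2me^{-kt/32}$.
\end{proof}

The next lemma shows that information can be halved at a small transport cost.

\begin{lemma}\label{lem:half}
Let $Z$ be isotropic and log-concave in $\R^d$, and suppose that $\MI=\MI(Z;W)<\infty$. Fix $0<\eta<1/2$ and let $\lambda=C\log^2(d/\eta)$. Then there is a random variable $Z'$ with the same law as $Z$ such that
\[
\MI(Z';W)\le\tfrac12\MI+\eta,\qquad \E\,\Was^2\big(\Law(Z|W),\Law(Z'|W)\big)\le16\lambda\,\MI .
\]
\end{lemma}

\begin{proof}
Take $\beta$ independent of $(Z,W)$. Let $\zeta$ be the first time in $[0,1/\lambda]$ at which $\|A_t\|_{\mathrm{op}}\ge2$, with $\zeta=\infty$ if there is none. By \eqref{eq:KL}, $\P(\zeta<\infty)\le\eta/d$.

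Fix $s\ge0$, and put
\[
h_s=\E[Z|W,\mathcal F_s]-a_s,\qquad G=a_\zeta-a_{\zeta\wedge s}.
\]
The stopped martingale has total quadratic variation at most $(4/\lambda+\lambda)I\preceq2\lambda I$. Therefore $\E[e^{u\cdot G}|\mathcal F_s]\le e^{\lambda|u|^2}$ for every vector $u$. Condition on $(W,\mathcal F_s)$ and apply the Donsker--Varadhan inequality with $u=h_s/(2\lambda)$. Since $\MI(G;W|\mathcal F_s)\le\MI$, this gives
\[
\E[h_s\cdot G]\le2\lambda\MI+\tfrac12\E|h_s|^2 .
\]
The remainder $Z-a_s-G=Z-a_{\zeta\vee s}$ has second moment at most $\E[\mathbf 1_{\zeta<\infty}\tr A_\zeta]\le2\eta$. Thus
\[
\E|h_s|^2=\E[h_s\cdot(Z-a_s)]\le2\lambda\MI+\tfrac34\E|h_s|^2+2\eta,
\]
and so $\E|h_s|^2\le8\lambda\MI+8\eta$. Set $t=1/(8\lambda)$. By Girsanov's theorem,
\[
\MI(\mathcal F_t;W)=\frac12\int_0^t\E|h_s|^2ds\le\tfrac12\MI+\eta .
\]

Draw $Z'$ from $\mu_t$, independently of $W$ given $\mathcal F_t$. The first claim follows by data processing. Since $\mu_t$ is $t$-strongly log-concave, Talagrand's inequality gives
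\[
\E\,\Was^2\big(\Law(Z|W,\mathcal F_t),\mu_t\big)\le\frac2t\,\MI(Z;W|\mathcal F_t)\le16\lambda\MI .
\]
The second claim follows by averaging these couplings conditionally on $W$.
\end{proof}

\subsection{Correlation Inequalities}

\begin{lemma}\label{lem:fkg}
\leavevmode
\begin{enumerate}
\item For any two pairs $p,q$ of vertices, $|\Cov(s_p,s_q)|\le\min(\sigma_p^2,\sigma_q^2)$.
\item Let $(u_i)$ be a finite list of vertices, with repetitions allowed. Let $Y_i=X_{u_i}+R\xi_i$, where $R>0$ and $\xi\sim\gamma$ is independent of $X$. The density $e^{-\Phi}$ of $Y$ satisfies
\[
\nabla^2\Phi(y)=R^{-2}(I-Q(y)),\qquad Q_{ij}(y)=R^{-2}\Cov(X_{u_i},X_{u_j}|Y=y).
\]
The matrix $Q(y)$ is positive semidefinite, with nonnegative entries and row sums at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f$ is convex, then $(a,b)\mapsto e^{-f(a-b)}$ is log-supermodular. So the FKG and Holley inequalities apply to \eqref{eq:model}, with any additional single-site terms \cite{KR}. They show that covariances of coordinates are nonnegative, and that means are nondecreasing in the value at which $x_0$ is pinned.

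For any vertex $w$, the vector $(X_u-X_w)_{u\ne w}$ again has a density of the form \eqref{eq:model}. Hence $\Cov(X_u-X_w,X_v-X_w)\ge0$. Equivalently, $\sigma^2$ satisfies the triangle inequality. Part (1) now follows from
\[
2\Cov(s_{uv},s_{ab})=\sigma_{ub}^2-\sigma_{vb}^2+\sigma_{va}^2-\sigma_{ua}^2 .
\]

In part (2), the formula for the Hessian follows by differentiating the Gaussian convolution. Conditioning on $Y$ adds only single-site terms, so $Q_{ij}\ge0$. Also,
\[
\sum_jQ_{ij}(y)=\frac d{dh}\Big|_{h=0}\E[X_{u_i}|Y=y+h\mathbf 1].
\]
Given $Y=y+h\mathbf 1$, the vector $X-h\mathbf 1$ follows the model with observation $y$ and with $x_0$ pinned at $-h$. Its mean is nonincreasing in $h$, so the derivative is at most $1$.
\end{proof}

\subsection{Bounds near the Boundary}

For $a\in\R^2$ let $|a|_e=|\Sigma_e^{-1/2}a|$. For $u\in\R^d$ let $\|u\|_*=\sum_e|u_e|_e$.

\begin{lemma}\label{lem:bd}
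Let $Z\sim\mu$ and $\Gamma(B)\le\Gamma$.
\begin{enumerate}
\item We have $\P(Z_e+a\notin K_e)\le C|a|_e$ and $\|\Law(Z+u)-\mu\|_{\mathrm{TV}}\le C\|u\|_*$.
\item We have $|(0,1)|_e\le1$ and $\E|(1,f_e'(s_e))|_e\le C/\sigma_e$.
\item Let $\delta\le1/\Gamma$. In the stationary flow, reflections that occur less than $\delta$ after the previous reflection have rate at most $C\delta\Gamma^2$ per unit time.
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{app:flow}.

\section{Proof of the Main Result for Ideal Dynamics}\label{sec:mix}

Put $M=BB^\top$. In the variables $M^{-1/2}z$ and $M^{-1/2}Bv$, the dynamics take the same form with $B=I$. We therefore assume in this section that $B=I$ and $\Cov(\mu)\preceq I$. Write $H(\rho)=\KL(\rho\|\mu)$.

\begin{lemma}\label{lem:entropy}
Let $\rho$ and $\nu$ have finite second moments and finite $H$. Let $\rho'$ be the law after one step of Algorithm \ref{alg:hmc} from $\rho$, and let $\Delta=H(\rho)-H(\rho')$. Then
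\[
H(\rho')-H(\nu)\le4\Delta+\sqrt{2\Delta}\;\Was(\rho',\nu).
\]
\end{lemma}

\begin{proof}
Let $(z_t,v_t)$ be the flow started from $\rho\otimes\gamma$. Its relative entropy with respect to $\mu\otimes\gamma$ is $H(\rho)$ at every time. In particular $\sup_t\E|v_t|^2<\infty$, so all the second moments below are finite. By convexity and the chain rule,
\begin{equation}\label{eq:cond}
\E\,\KL\big(\Law(v_\tau|z_\tau)\,\|\,\gamma\big)\le\Delta .
\end{equation}

Let $S$ be a smooth map with $S(K)\subset K$ whose Jacobian is bounded, symmetric and at least $I/2$. Consider $\varphi(t)=v_t\cdot(S(z_t)-z_t)$. At a reflection, $v_t$ gains a positive multiple of the inner normal. Since $S(z_t)\in K$, the jump of $\varphi$ is nonnegative. Moreover $\E\varphi(0)=0$ and $\tau$ is exponential, so
\[
\E\varphi(\tau)\ge\E\int_0^\tau\dot\varphi(t)\,dt=\E\dot\varphi(\tau)
=\E\big[v_\tau^\top(\nabla S(z_\tau)-I)v_\tau-\cc\cdot(S(z_\tau)-z_\tau)\big].
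\]
We apply the Donsker--Varadhan inequality twice, conditionally on $z_\tau$, and use \eqref{eq:cond}. Linear test functions give $\E\varphi(\tau)\le\sqrt{2\Delta}\,\|S-\mathrm{id}\|_{L^2(\rho')}$. The test function $-\frac12v^\top(\nabla S-I)v$ gives
\[
\E[v_\tau^\top(\nabla S(z_\tau)-I)v_\tau]\ge\int\log\det\nabla S\,d\rho'-2\Delta .
\]
Combining the three bounds,
\begin{equation}\label{eq:S}
\int\big[\log\det\nabla S-\cc\cdot(S-\mathrm{id})\big]d\rho'\le2\Delta+\sqrt{2\Delta}\,\|S-\mathrm{id}\|_{L^2(\rho')} .
\end{equation}

Let $T=\nabla\psi$ be the Brenier map from $\rho'$ to $\nu$. We claim that \eqref{eq:S} holds for $S=(\mathrm{id}+T)/2$. Put
\[
\psi_j(z)=\sup\{z\cdot y-\psi^*(y):y\in K,\ |y|\le j\}.
\]
Its gradient lies in $K\cap\{|y|\le j\}$. On $\{|T|\le j\}$ it agrees with $\psi$, and so do its first two derivatives almost everywhere. Apply \eqref{eq:S} with $T$ replaced by a mollification of $\nabla\psi_j$. Remove the mollification, and then let $j\to\infty$. Both limits are justified by Fatou's lemma for $\log\det\nabla S\ge-d\log2$, and by dominated convergence for the other terms. This proves the claim.

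Finally, $\log\det\frac{I+\nabla T}2\ge\frac12\log\det\nabla T$. By McCann's change of variables formula \cite{Mc},
\[
\int[\log\det\nabla T-\cc\cdot(T-\mathrm{id})]\,d\rho'=H(\rho')-H(\nu).
\]
Multiplying \eqref{eq:S} by $2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
Write $\MI_k=\MI(Z_k;W)=\E H(\Law(Z_k|W))$. Apply Lemma \ref{lem:half} to $Z_{k+1}$ in isotropic coordinates. Since $\Cov(\mu)\preceq I$, its Wasserstein bound also holds in the present coordinates. Now apply Lemma \ref{lem:entropy} with $\rho=\Law(Z_k|W)$ and $\nu=\Law(Z'|W)$, and average over $W$. With $\Delta=\MI_k-\MI_{k+1}$, the Cauchy--Schwarz inequality gives
\[
\tfrac12\MI_{k+1}-\eta\le4\Delta+\sqrt{32\lambda\Delta\,\MI_{k+1}}\le36\lambda\Delta+\tfrac14\MI_{k+1}.
\]
Hence $\MI_{k+1}-4\eta\le\frac{144\lambda}{1+144\lambda}(\MI_k-4\eta)$. Iterate, and replace $\eta$ by $\eta/4$.
\end{proof}

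\section{Preconditioning}\label{sec:pre}

For a matrix $F$, define
\[
w(F)=\max_i\sum_{j:\,F_{ij}\ne0}\max(1,|F_{ij}|).
\]
This bounds both the number of nonzero entries and the norm of each row. We have $w(FG)\le w(F)w(G)$ and $w([F,G])\le w(F)+w(G)$, where $[F,G]$ denotes concatenation of columns. We will also use
\begin{equation}\label{eq:split}
(F+G)\,\Xi\,(F+G)^\top\preceq2F\Xi F^\top+2G\Xi G^\top\qquad\text{for }\Xi\succeq0 .
\end{equation}

\subsection{Shortening a List of Differences}

\begin{lemma}\label{lem:part}
Let $2\le R\le q\le m$, and let $2q$ indices be matched into $q$ pairs. Let $D$ be the $q\times2q$ matrix with one row $(e_i-e_j)^\top$ for each pair $(i,j)$. Let $Q$ be a positive semidefinite $2q\times2q$ matrix with nonnegative entries and row sums at most $1$. Then
\[
D=SD'+S'\Pi,\qquad w(S),\,w(S')\le C\ell,\qquad \Pi^\top\Pi\preceq2R^2(I-Q),
\]
where $D'$ consists of at most $C\big(q\ell/R+R\tr(DQD^\top)\big)$ rows of $D$.
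\end{lemma}

\begin{proof}
Add a vertex $\partial$, and set $y_\partial=0$. Join $i\ne j$ with weight $Q_{ij}$, and join $i$ to $\partial$ with weight $1-\sum_jQ_{ij}$. The Dirichlet energy of this graph is $y^\top(I-Q)y$. Every vertex other than $\partial$ has weighted degree at most $1$.

\emph{Partition.} For a set $\mathsf P$ of vertices, let $\bar y_{\mathsf P}$ be the average of $y$ over $\mathsf P$ if $\partial\notin\mathsf P$, and $0$ otherwise. Start with a single piece containing all vertices. Suppose that, for some piece $\mathsf P$ and some $y$, the energy of the edges inside $\mathsf P$ is less than $\frac1{2R^2}\sum_{i\in\mathsf P}(y_i-\bar y_{\mathsf P})^2$. Cheeger's inequality, in its Dirichlet form if $\partial\in\mathsf P$, gives a nonempty set $\mathsf A\subset\mathsf P\setminus\{\partial\}$ that is joined to $\mathsf P\setminus\mathsf A$ by weight at most $|\mathsf A|/R$. If $\partial\notin\mathsf P$, we may take $|\mathsf A|\le|\mathsf P|/2$. Split off $\mathsf A$, and repeat for as long as possible.

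Each vertex is split off at most $1+\log_2(2q)$ times. So if $o(i)$ is the weight from $i$ to vertices outside its final piece, then
\[
\sum_{i\ne\partial} o(i)\le Cq\ell/R .
\]
Define $(\Pi y)_i=y_i-\bar y_{\mathsf P}$, where $\mathsf P$ is the final piece containing $i$. By the stopping rule, $\Pi^\top\Pi\preceq2R^2(I-Q)$.

\emph{Few pieces are joined by pairs.} Call a pair \emph{crossing} if its ends lie in different pieces. Call a piece \emph{small} if it has at most $R$ vertices and does not contain $\partial$. Let $(i,j)$ be a crossing pair with $i$ in a small piece $\mathsf P$, and put $a=e_i-e_j$. Since $Q\succeq0$,
\[
1-o(i)-o(j)\le\mathbf 1_{\mathsf P}^\top Qa\le(\mathbf 1_{\mathsf P}^\top Q\mathbf 1_{\mathsf P})^{1/2}(a^\top Qa)^{1/2}\le(R\,a^\top Qa)^{1/2}.
\]
So either $o(i)+o(j)\ge\frac12$ or $a^\top Qa\ge\frac1{4R}$. The number of such pairs is therefore at most $Cq\ell/R+4R\tr(DQD^\top)$. At most $2q/R+1$ pieces are not small. Hence the crossing pairs meet at most $q'=C(q\ell/R+R\tr(DQD^\top))$ pieces.

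\emph{A greedy spanner.} Regard the crossing pairs as edges between these pieces. Go through them in any order, and keep a pair unless its two pieces are already joined by a path of at most $C\ell$ kept pairs. A graph on at most $2m+1$ vertices with minimum degree $3$ has a cycle of length at most $C\ell$. So the kept graph has no such subgraph, and at most $2q'$ pairs are kept. Let $D'$ consist of their rows.

For any pair $(i,j)$, with pieces $\mathsf P\ni i$ and $\mathsf P'\ni j$,
\[
y_i-y_j=(\Pi y)_i-(\Pi y)_j+\bar y_{\mathsf P}-\bar y_{\mathsf P'} .
\]
Telescope $\bar y_{\mathsf P}-\bar y_{\mathsf P'}$ along a short path of kept pairs, and apply the same identity to each pair on the path. This expresses $y_i-y_j$ as a signed sum of at most $C\ell$ entries of $D'y$ and $\Pi y$.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $P$ be a list of at most $m$ pairs of vertices with $\sigma_p\le h$ for all $p\in P$. Then there is a matrix $F$ with $w(F)\le\Lambda$ and $\Cov((s_p/h)_{p\in P})\preceq FF^\top$.
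\end{lemma}

\begin{proof}
By scaling, take $h=1$. Write $\Sigma_P=\Cov((s_p)_{p\in P})$ and $q=|P|$. Fix $R=C_1\ell^2\exp(\sqrt{\ell\log\ell})$, where $C_1$ is a large constant. If $q<R$, take $F=\sqrt q\,I$.

Otherwise, apply Lemma \ref{lem:fkg}(2) to the $2q$ ends of the pairs in $P$. The resulting vector $Y$ is log-concave. With $D$ as in Lemma \ref{lem:part},
\[
D\Cov(Y)D^\top=\Sigma_P+2R^2I,\qquad 
\E\tr(DQ(Y)D^\top)=R^{-2}\sum_p\E\Var(s_p|Y)\le q/R^2 .
\]
By Markov's inequality, Lemma \ref{lem:BL} applies with $\mathcal G=\{\tr(DQD^\top)\le q\ell^2/(c_0R^2)\}$. We obtain at most $C\ell^3$ points $y_l\in\mathcal G$ with $\Cov(Y)\preceq\sum_l\Xi_l$, where $\Xi_l=\Xi(y_l)$.

Apply Lemma \ref{lem:part} to each $Q(y_l)$. This gives $D=S_lD_l'+S_l'\Pi_l$, where $D_l'$ corresponds to a sublist $P_l$ with
\[
|P_l|\le Cq\ell^2/R\le q\exp(-\sqrt{\ell\log\ell}).
\]
By recursion, let $F_l$ satisfy $\Sigma_{P_l}\preceq F_lF_l^\top$. We now use the two terms of $\Xi_l^{-1}$ separately. Since $\Xi_l\preceq\Cov(Y)$,
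\[
D_l'\Xi_lD_l'^\top\preceq F_lF_l^\top+2R^2I .
\]
Since $\Pi_l^\top\Pi_l\preceq2R^4\nabla^2\Phi(y_l)\preceq2R^4\Xi_l^{-1}$, we also have $\Pi_l\Xi_l\Pi_l^\top\preceq2R^4I$. By \eqref{eq:split},
\[
\Sigma_P\preceq\sum_lD\Xi_lD^\top\preceq FF^\top,\qquad 
F=\big[\sqrt2\,S_lF_l,\ \ 2R\,S_l,\ \ 2R^2S_l'\big]_l .
\]
Thus $w(F)\le C\ell^4(\max_lw(F_l)+R^2)$. The recursion has depth at most $1+\sqrt{\ell/\log\ell}$, so
\[
w(F)\le R^2(C\ell^4)^{2+\sqrt{\ell/\log\ell}}\le\Lambda. \qedhere
\]
\end{proof}

\subsection{Combining the Scales}

Velocities assigned to a list of differences need not come from velocities of the vertices. We therefore apply Lemma \ref{lem:scale} to the edges of a tree.

\begin{lemma}\label{lem:tree}
There is a tree on $\{0,\dots,n\}$, whose edges are arbitrary pairs of vertices, in which every path has at most $C\ell$ edges and
\[
\sum_e\frac1{\sigma_e}\sum_{p\in\mathrm{path}(e)}\sigma_p\le Cm\ell .
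\]
\end{lemma}

\begin{proof}
Apply the theorem of Fakcharoenphol, Rao and Talwar \cite{FRT} to the metric $\sigma$. It gives random nested partitions whose clusters at level $j$ have diameter at most $2^j$. Moreover, the first level $j(u,v)$ at which $u$ and $v$ share a cluster satisfies $\E\,2^{j(u,v)}\le C\ell\sigma_{uv}$.

A singleton is its own leader. Let the leader of any other cluster be the leader of a largest child, and join to it the leaders of the other children. From any vertex, successive edges towards the root belong to distinct levels, and each at least doubles the size of the cluster. So the path from $u$ to $v$ has at most $2\log_2(n+1)$ edges and length at most $4\cdot2^{j(u,v)}$. The stated bound therefore holds in expectation.
\end{proof}

\begin{lemma}\label{lem:B0}
There is a matrix $B_0$ with rows $b_1,\dots,b_n$, each having at most $\Lambda$ nonzero entries, such that, with $b_0=0$,
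\[
\Cov(X)\preceq B_0B_0^\top,\qquad\sum_{e=(u,v)}\frac{|b_u-b_v|}{\sigma_e}\le m\Lambda .
\]
\end{lemma}

\begin{proof}
For each edge $p$ of the tree, let $h_p$ be the power of $2$ in $[\sigma_p,2\sigma_p)$. Let $\widehat\Sigma$ be the covariance of the $n$ variables $s_p/h_p$. Let $\widehat\Sigma_j$ be its block on $\{p:h_p=2^j\}$, and let $F_j$ be the matrix given by Lemma \ref{lem:scale} for this block.

Put $J=\lceil\log_2n\rceil+1$. By Lemma \ref{lem:fkg}(1), entries of $\widehat\Sigma$ between blocks $j$ and $j'$ with $|j-j'|\ge J$ are at most $1/n$ in absolute value. Group the blocks by $j$ modulo $J$, and apply the Cauchy--Schwarz inequality across the $J$ groups. This gives
\[
\widehat\Sigma\preceq J\Big(\bigoplus_j\widehat\Sigma_j+I\Big)\preceq FF^\top,\qquad F=\sqrt J\,\Big[\bigoplus_jF_j,\ I\Big],\qquad w(F)\le\Lambda .
\]
Each $x_u$ is a signed sum of the $s_p$ along the tree path from $0$ to $u$. Let $b_u$ be the same signed sum of the rows $h_pF_{p,\cdot}$. Then $\Cov(X)\preceq B_0B_0^\top$, and $|b_u-b_v|\le2w(F)\sum_{p\in\mathrm{path}(u,v)}\sigma_p$. Lemma \ref{lem:tree} gives the remaining claims.
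\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pre}]
It remains to include the variables $t_e$. Obtain $Y$ from $Z\sim\mu$ by adding an independent standard exponential to each $t_e$. Then $\Cov(\mu)\preceq\Cov(Y)$. Up to a constant, $Y$ has the convex potential
\[
\Phi(x,t)=\sum_e t_e-\sum_e\log\big(t_e-f_e(s_e)\big).
\]
Each $t_e-f_e(s_e)$ is now a sum of two exponentials. So Lemma \ref{lem:BL} applies with $\mathcal G=\{\max_e(t_e-f_e(s_e))\le C\ell\}$. We obtain at most $C\ell^3$ points $y_l\in\mathcal G$ with $\Cov(Y)\preceq\sum_l\Xi_l$.

Let $G_l$ be the Jacobian of $x\mapsto(f_e(s_e))_e$ at $y_l$, which exists almost surely. Put
\[
J_l=\begin{pmatrix}I\\G_l\end{pmatrix},\qquad E=\begin{pmatrix}0\\I\end{pmatrix},\qquad N_l=\begin{pmatrix}-G_l&I\end{pmatrix}.
\]
Then $I_d=J_l\begin{pmatrix}I&0\end{pmatrix}+EN_l$. The $x$-block of $\Xi_l$ is at most $\Cov(X)$. Since the $f_e$ are convex and $y_l\in\mathcal G$, we have $N_l^\top N_l\preceq C\ell^2\nabla^2\Phi(y_l)$. Hence $N_l\Xi_lN_l^\top\preceq C\ell^2I$. By \eqref{eq:split},
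\[
\Cov(\mu)\preceq BB^\top,\qquad B=\big[\sqrt2\,J_lB_0,\ \ C\ell\,E\big]_l .
\]
The rows of $B$ have at most $\Lambda$ nonzero entries. For an edge $e=(u,v)$,
\[
\|\Sigma_e^{-1/2}B_e\|_{\mathrm{op}}\le C\sum_l\Big(\big|\big(1,f_e'(s_e(y_l))\big)\big|_e\,|b_u-b_v|+\ell\,|(0,1)|_e\Big).
\]
The $x$-parts of the sampled points have law $\pi$ and are independent of $B_0$. So Lemmas \ref{lem:bd}(2) and \ref{lem:B0} give $\E\,\Gamma(B)\le m\Lambda$. Markov's inequality completes the proof.
\end{proof}

\section{Proofs of the Main Results on Running Time}\label{sec:sim}

\begin{proof}[Proof of Theorem \ref{thm:sim}]
Discard the zero columns of $B$, so that $N\le2bm$. Write $z_t=z_0+Bq_t$. Between reflections, each coordinate of $q$ has constant acceleration. For each coordinate we store its value and its velocity at the time of its last update. The position, velocity and acceleration of any $z_e$ can then be computed in $O(b)$ operations. A reflection at the edge $e$ changes only the $O(b)$ coordinates on which $B_e$ is supported. Initialization and output cost $O(bm)$.

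It remains to locate the reflections. Put $M_e=B_eB_e^\top$ and $\rho=C\sqrt{\log(\Gamma/\eta)}$. Let $\delta_0$ be the largest power of $2$ below $\eta/(C\Gamma^2)$. On each successive unit interval we call the following routine with the set of all edges, stopping at time $\tau$.

\begin{alg}[Advancing through a window $[t,t+\delta)$ with a set of edges]\label{alg:window}
\leavevmode
\begin{enumerate}
\item Remove from the set every edge $e$ for which all four points $z_e(t)\pm2\rho\delta M_e^{1/2}e_j$, $j=1,2$, lie in $K_e$. If no edge remains, return.
\item If $\delta>\delta_0$, call the routine on the first half of the window and then on the second half. Both calls use the set that remained after step (1).
\item If $\delta=\delta_0$, compute the exit times of the remaining edges. If the earliest lies in the window, carry out that reflection.
\end{enumerate}
\end{alg}

Let $\mathcal E$ be the event that the true trajectory has the following two properties up to time $\lceil\tau\rceil$:
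\begin{itemize}
\item for every edge $e$ and every dyadic window of length $\delta\in[\delta_0,1]$, the integral of $|M_e^{-1/2}\dot z_e|$ over the window is at most $\rho\delta$;
\item no two reflections are less than $\delta_0$ apart.
\end{itemize}
By stationarity, $M_e^{-1/2}\dot z_e$ is a standard Gaussian in $\R^2$ at each fixed time. Apply Jensen's inequality to the function $e^{r^2/4}$. It shows that the first property fails for a given edge and window with probability at most $2e^{-\rho^2/4}$. There are at most $2/\delta_0$ windows per unit time, and $\E\lceil\tau\rceil\le2$. Together with Lemma \ref{lem:bd}(3), this gives $\P(\mathcal E)\ge1-\eta$.

On $\mathcal E$, convexity shows that a removed edge stays in the interior of $K_e$ throughout the window. Also, each shortest window contains at most one reflection. So the simulation is exact.

Each call costs $O(b)$ per edge passed to it. Except at the top level, these edges survived step (1) in the parent window. By stationarity and Lemma \ref{lem:bd}(1), the expected number of edges that would survive step (1) along the true trajectory, in a given window of length $\delta$, is at most $C\rho\delta\Gamma$. Each of the $O(\log(\Gamma/\eta))$ levels therefore costs at most $Cb\rho\Gamma$ in expectation.
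\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eta=\epsilon^2/C$. By Appendix \ref{app:pre}, a matrix $B$ satisfying Theorem \ref{thm:pre} can be computed in polynomial time with probability at least $0.95$. Fix such a $B$. Let $\Gamma=m\Lambda$ be the bound on $\Gamma(B)$, and put $\alpha=\eta/\Gamma$.

The preprocessing also draws one point $W$ whose law is within $\eta$ of $\mu$. The sampler starts from $W+\alpha B\xi$, with a fresh $\xi\sim\gamma$. It takes $k=\lceil C\log^3(m/\eta)\rceil$ steps, each simulated by Theorem \ref{thm:sim} with error $\eta/k$, and returns the $x$-coordinates. Let $\mathsf T\le m\Lambda\log^5(1/\epsilon)$ be the sum of the $k$ cost bounds. The sampler stops with an arbitrary output if its cost exceeds $\mathsf T/\eta$, or if it encounters a point outside $K$.

We compare this with an ideal experiment in which $Z_0\sim\mu$ and $\widetilde W=Z_0-\alpha B\xi$. Since $\Cov(\mu)\preceq BB^\top$,
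\[
\MI(Z_0;\widetilde W)\le\tfrac d2\log(1+\alpha^{-2}).
\]
Theorem \ref{thm:mix} then gives $\MI(Z_k;\widetilde W)\le2\eta$. By Pinsker's inequality, $\Law(\widetilde W,Z_k)$ is within $\sqrt\eta$ of $\Law(\widetilde W)\otimes\mu$. The chain is stationary. So, by Theorem \ref{thm:sim} and Markov's inequality, the simulation is exact and within its budget except with probability $2\eta$. Its expected cost is at most $2\mathsf T$.

By Lemma \ref{lem:bd}(1), the laws of $(W,W+\alpha B\xi)$ and $(\widetilde W,Z_0)$ differ in total variation by at most $\eta+C\alpha\E\|B\xi\|_*\le C\eta$. Hence, on average over $W$, the actual sampler has conditional error at most $C\sqrt\eta$. Its average cost is at most $2\mathsf T+C\eta\cdot\mathsf T/\eta\le C\mathsf T$. Markov's inequality in $W$ completes the proof.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{The Cost of Preprocessing}
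Our preprocessing calls a general log-concave sampler polynomially many times. Theorem \ref{thm:main} thus improves the cost of drawing many samples, and does not improve the cost of drawing the first one. It is open whether $B$ and $W$ can be found in almost linear time.

\subsection{Other Models}
Theorems \ref{thm:mix} and \ref{thm:sim} make no essential use of the fact that the potentials depend on differences. That structure enters through Lemma \ref{lem:fkg} and the graph arguments of Section \ref{sec:pre}. It would be interesting to find sparse preconditioners for general convex pair potentials $f(x_u,x_v)$ and for flow polytopes. We also do not know whether $\Lambda$ can be replaced by a power of $\log m$.

\appendix

\section{The Reflected Flow}\label{app:flow}

\subsection{Construction}
Almost every $p\in\partial K$ has a unique outer normal $\nn$. On pairs $(p,v)$, define the flux measure $|\nn\cdot Bv|\,\mu(p)\,dS(p)\,\gamma(dv)$. It is finite because $\mu$ has exponential tails.

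The free flow \eqref{eq:flow} preserves Lebesgue measure and the energy $\cc\cdot z+|v|^2/2$. The map sending $(p,v,r)$ to the free state at time $r$ has Jacobian $|\nn\cdot Bv|$. By the area formula, almost no free trajectory meets $\partial K$ tangentially or at a point without a unique normal. The area formula also shows that the map from the start of a flight to its end preserves the flux measure. Reflection preserves it as well. Flights have finite length, because the sets $K\cap\{\cc\cdot z\le\mathrm{const}\}$ are compact.

The reflected flow is therefore the suspension of an invertible map that preserves a finite measure. By Poincar\'e recurrence, the flight times almost surely have infinite sum. So the flow is defined for all time and preserves $\mu\otimes\gamma$. The intensity of reflections in the stationary flow is the flux measure restricted to $\{\nn\cdot Bv>0\}$.

\subsection{Proof of Lemma \ref{lem:bd}}
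We use standard bounds on isotropic log-concave densities \cite{LV2}. In dimensions one and two, such a density is at most $Ce^{-|y|/C}$. In dimension one, it is at most $1$ everywhere and at least $1/C$ at its median.

(1) The density of $Z_e$ is unimodal on lines. Integrating along lines parallel to $a$ and using the exponential bound gives $\|\Law(Z_e+a)-\Law(Z_e)\|_{\mathrm{TV}}\le C|a|_e$. This proves the first claim. By a union bound, $\P(Z+u\notin K)\le C\|u\|_*$. The densities of $Z$ and $Z+u$ have a constant ratio where both are positive. Their total variation distance therefore equals $\max_\pm\P(Z\pm u\notin K)$, which proves the second claim.

(2) Drop the subscript $e$, and let $\beta=\Cov(t,s)/\sigma^2$. Since $\Var(t-\beta s)\ge1$,
\[
|(a_1,a_2)|_e\le|a_1|/\sigma+|a_2-\beta a_1| .
\]
It thus suffices to show that $\E|f'(s)-\beta|\le C/\sigma$.

Let $e^{-\psi}$ be the density of $s$, and let $s_0$ be its median. At $s_0$ we take right derivatives. By Pr\'ekopa's theorem, $\psi-f$ is convex on the support. Unimodality gives $\E|\psi'|\le2/\sigma$, and monotonicity of $\psi'$ gives $|\psi'(s_0)|\le2\E|\psi'|$. Therefore
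\[
\E|f'(s)-f'(s_0)|\le\E|\psi'(s)-\psi'(s_0)|\le6/\sigma .
\]
Similarly, $g(s)=f(s)-f(s_0)-f'(s_0)(s-s_0)$ lies between $0$ and the same expression for $\psi$. By the density bounds, $\E g^2\le C$. Hence $|\beta-f'(s_0)|=|\Cov(g,s)|/\sigma^2\le C/\sigma$.

(3) For $u\in\R^d$ and $r\ge0$, put
\[
\phi_r(u)=\int_{\partial K}(\nn\cdot u)_+\mathbf 1\{p-ru\in K\}\,\mu(p)\,dS(p),\qquad \mathsf S(r)=\P(Z+ru\in K).
\]
Integrating along lines parallel to $u$ gives $1-\mathsf S(\delta)=\int_0^\delta e^{r\cc\cdot u}\phi_r(u)\,dr$. Letting $\delta\to0$ and using (1), we get $\phi_0(u)\le C\|u\|_*$. By the divergence theorem,
\[
|\cc\cdot u|=|\phi_0(u)-\phi_0(-u)|\le C\|u\|_* .
\]
The function $\mathsf S$ is log-concave by Pr\'ekopa's theorem, so $e^{\delta\cc\cdot u}\phi_\delta(u)\ge\phi_0(u)\mathsf S(\delta)$. It follows that
\begin{equation}\label{eq:chord}
\phi_0(u)-\phi_\delta(u)\le\phi_0(u)\big(1-\mathsf S(\delta)+\delta|\cc\cdot u|\big)\le C\delta\|u\|_*^2 .
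\end{equation}

Let $g=B^\top\cc$. Then $|g|^2=\cc\cdot Bg\le C\Gamma|g|$, and so $\|Bg\|_*\le C\Gamma^2$. Consider a trajectory that arrives at $p\in\partial K$ with velocity $v$, and put $v'=v+\delta g/2$. For $0\le r\le\delta$, its free position $r$ time units earlier is $p-rB(v+rg/2)$. This is a convex combination of $p$, $p-\delta Bv$ and $p-\delta Bv'$. If the flight was shorter than $\delta$, one of the last two points must lie outside $K$.

Now use $(\nn\cdot Bv)_+\le(\nn\cdot Bv')_++\delta|\nn\cdot Bg|$ together with \eqref{eq:chord}. The rate of such reflections is at most
\[
C\delta\,\E\big[\|Bv\|_*^2+\|Bv'\|_*^2+\|Bg\|_*\big]\le C\delta\Gamma^2 .
\]
The last step uses $\delta\le1/\Gamma$ and the fact that each $B_e$ has rank two. \qed

\section{Preprocessing in Polynomial Time}\label{app:pre}

A log-concave density with an evaluation oracle and balls as in Assumption \ref{as:cost} can be sampled to total variation error $\eta$. The time required is polynomial in the dimension, $\log(R_0/r_0)$ and $\log(1/\eta)$ \cite{LV1}. This provides $W$, and the samples of $Y$ used in Section \ref{sec:pre}.

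The same sampler applies to the conditional laws in Lemma \ref{lem:fkg}(2). Indeed, every $\sigma_p$ is at least $r_0/\mathrm{poly}(m)$. With high probability, every sampled point is within $\mathrm{poly}(m)R_0$ of the given centre. So the added quadratic term is at most $\mathrm{poly}(mR_0/r_0)$ on the given balls, and the new ratio of radii is at most $\mathrm{poly}(mR_0/r_0)$. A centre is found by convex optimization.

The construction in Section \ref{sec:pre} uses Lemma \ref{lem:BL} at most $m\Lambda\le m^2$ times, so all these uses succeed with high probability. Apart from samples, it needs only the following two estimates.

First, we replace $\sigma$ by the metric obtained from an empirical covariance that is within a factor $2$ of $\Cov(X)$. This changes only constants, including an additive constant in $J$.

Second, we estimate each $Q(y_l)$ entrywise to accuracy $m^{-4}$. Since $Q\preceq I$, polynomially many samples suffice. We run the partition in Lemma \ref{lem:part} on the estimated weights, rounded up to $0$ if negative, and find the Cheeger cuts from eigenvectors. The energy inside a piece $\mathsf P$ changes by at most $Cm^{-3}\sum_{i\in\mathsf P}(y_i-\bar y_{\mathsf P})^2$. The weight of a cut changes by at most $Cm^{-3}|\mathsf A|$. Since $R\le m$, the lemma holds for the true $Q$ with $4R^2$ in place of $2R^2$.

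The partitions of \cite{FRT} can be sampled in polynomial time. The two bounds proved in expectation, in Lemma \ref{lem:tree} and in Theorem \ref{thm:pre}, each hold up to a factor $100$ with probability $0.99$. Taking all sampling errors polynomially small, the total failure probability is less than $0.05$.

\end{document}
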